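\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Exact sampling with arbitrary spectrum]
{Exact sampling with arbitrary spectrum and designs of nearly linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an invariant $M$-dimensional space of functions on a compact
connected homogeneous space. We show that the integral of every function in $W$
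equals its plain average over a fixed set of $CM\log^3(2M)$ points, where $C$ is
an absolute constant. The earlier general bound, due to Kane, is of order $M^2$,
and our result proves his conjectured linear bound up to the logarithmic factor.
We deduce exact sampling identities for arbitrary finite spectra, and bounds for
spherical and unitary designs which are uniform in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

For $S\subset[0,2\pi]$, let $PW_S$ be the space of functions in $L^2(\R)$ with
spectrum in $S$, and let $|S|$ be the Lebesgue measure of $S$ divided by $2\pi$.
When $S=[0,2\pi/m]$, every progression of step $m$ samples $PW_S$ exactly:
\begin{equation}\label{model}
\sum_{k\in\Z}|f(y+km)|^2=\frac1m\|f\|^2,\qquad f\in PW_S,\ y\in\R .
\end{equation}
Nitzan, Olevskii and Ulanovskii \cite{NOU1} asked how much of this example
survives for a general spectrum of small measure. Their basic case is
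\begin{equation}\label{cells}
S=\bigcup_{r\in I}\Big[\frac{2\pi r}m,\frac{2\pi(r+1)}m\Big],\qquad
I\subset\{0,\dots,m-1\},
\end{equation}
sampled on a union of progressions $\Lambda=J+m\Z$. Here the task is to choose
nodes $J$ for the trigonometric polynomials with spectrum $I$. Using the theorem
of Batson, Spielman and Srivastava \cite{BSS}, they obtained the lower inequality
in \eqref{model}, up to a constant, with $O(|I|)$ nodes. The two-sided estimate
was proved in \cite{NOU2} by means of the solution of the Kadison--Singer problem
\cite{MSS}. See \cite{BV1,BV2} for later results near the critical density.

These methods give inequalities. Our subject is the remaining feature of
\eqref{model}, the equality. It holds for $\Lambda=J+m\Z$, with the constant
$|J|/m$, precisely when
\begin{equation}\label{sums}
\sum_{y\in J}e^{2\pi iuy/m}=0,\qquad u\in(I-I)\setminus\{0\}.
\end{equation}
If the nodes may carry positive weights, Carath\'eodory's theorem gives a
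solution with at most $|I-I|$ nodes. With equal weights, \eqref{sums} is a
nonlinear system whose frequencies may occupy arbitrarily many different scales.

This is a case of a general problem. Let a compact group act continuously and
transitively on a compact connected space $X$, and let $\mu$ be the invariant
probability measure. Let $W$ be an invariant space of real continuous functions
with mean zero, of dimension $M\ge1$. Points $x_1,\dots,x_N\in X$ form a
\emph{design} for $W$ if
\[
\sum_{k=1}^Nf(x_k)=0,\qquad f\in W .
\]
Designs exist by a theorem of Seymour and Zaslavsky \cite{SZ}. Kane \cite{K}
proved that they exist for every $N>M(M-1)$, and conjectured that $CM$ points
always suffice.

A linear bound is known for spaces of \emph{all} functions up to a given degree,
with a constant depending on $X$. This is the theorem of Bondarenko, Radchenko
and Viazovska \cite{BRV} for spheres, extended to other manifolds in
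\cite{EMO,GG}. Those proofs move the nodes at the single scale fixed by the
degree. The following result allows any spectrum and any $X$.

\begin{theorem}\label{t1}
There is an absolute constant $C$ with the following property. For all $X$ and
$W$ as above and every $N\ge CM\log^3(2M)$, there is a design for $W$ consisting
of $N$ distinct points. It can be chosen so that, in addition,
\[
\frac12\int_Xf^2\,d\mu\le\frac1N\sum_{k=1}^Nf(x_k)^2\le2\int_Xf^2\,d\mu,
\qquad f\in W .
\]
\end{theorem}

Already for trigonometric polynomials of degree $M/2$, more than $M/2$ points are
needed. So the bound is optimal up to the logarithmic factor. We are not able to
remove this factor, and Kane's conjecture in its exact form remains open.

For the spectra \eqref{cells} we obtain an identity of the form \eqref{model}.

\begin{theorem}\label{t2}
Let $S$ be given by \eqref{cells}. There is a finite set $J\subset[0,m)$ such
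that $\Lambda=J+m\Z$ has density
\[
D(\Lambda)=\frac{|J|}m\le C|S-S|\log^3(2|I|)
\]
and
\[
\sum_{\lambda\in\Lambda}|f(\lambda)|^2=D(\Lambda)\|f\|^2,\qquad f\in PW_S .
\]
\end{theorem}

Unlike in \cite{NOU1}, the nodes need not be integers. The factor $|S-S|$ cannot
be improved in general, see Section 4.

Let us describe the proof of Theorem \ref{t1}. Replace each node by a nearly
uniform probability measure, so that the equations hold trivially, up to a
negligible error. We then shrink all these measures, one dyadic scale at a time.
At each scale, half of the measures are shrunk around random points. The other
half are slightly reweighted to cancel the resulting error. The cancellation is
possible as long as the nodes form a good sampling set for $W$.

The difficulty is to preserve this sampling property through an unbounded number
of scales, since a small loss at each scale would destroy it. We make the
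correction linear in the random error. Then the sampling operator is essentially
a martingale, and its total variance does not depend on the number of scales.

Rounding by a martingale which respects linear constraints is an idea from
discrepancy theory \cite{B,LM}. The gradual shrinking of measures is in the spirit
of Eldan's stochastic localization \cite{E}. The use of a sampling inequality to
solve the design equations goes back to \cite{BRV}.

Section 2 states two inequalities for random matrices. Theorem \ref{t1} is proved
in Section 3 and Theorem \ref{t2} in Section 4. Section 5 contains other
applications and open problems.

Throughout, $C$ and $c$ are positive absolute constants, which may change from
line to line. We write $\|\cdot\|$ for the operator norm of a matrix and
$\|\cdot\|_{HS}$ for its Hilbert--Schmidt norm. Inequalities between symmetric
matrices are meant in the sense of quadratic forms. If $\nu$ is a probability
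measure and $B$ is a function whose values are symmetric matrices, we set
$\Var_\nu B=\int B^2d\nu-(\int B\,d\nu)^2$. Since
$\langle(\Var_\nu B)w,w\rangle=\min_a\int|Bw-a|^2d\nu$, we have
\begin{equation}\label{varcomp}
\tfrac12\nu\le\nu'\le\tfrac32\nu\quad\Longrightarrow\quad
\tfrac12\Var_\nu B\le\Var_{\nu'}B\le\tfrac32\Var_\nu B
\end{equation}
for probability measures $\nu,\nu'$. The same holds for covariance matrices.

\section{Two inequalities for random matrices}

The first result is the matrix Rosenthal inequality. It follows from
\cite[Theorem A.1]{CGT} by symmetrization. We shall also use it for scalars.

\begin{theorema}
Let $Z_k$ be finitely many independent symmetric $M\times M$ random matrices with
mean zero, and let $p\ge\max(2,\log M)$. Then
\[
\Big(\E\Big\|\sum_kZ_k\Big\|^p\Big)^{1/p}\le
C\sqrt p\,\Big\|\sum_k\E Z_k^2\Big\|^{1/2}
+Cp\Big(\sum_k\E\|Z_k\|^p\Big)^{1/p}.
\]
\end{theorema}

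The second is a special case of the noncommutative John--Nirenberg inequality of
Junge and Musat \cite{JM}, namely $\|x\|_p\le Cp\|x\|_{BMO}$. We write $\E_i$ for
the conditional expectation at time $i$.

\begin{theoremb}
Let $d_1,\dots,d_T$ be martingale differences whose values are symmetric
$M\times M$ matrices. Assume that almost surely, for every $i$,
\[
d_i^2+\E_i\sum_{j>i}d_j^2\le\beta^2\,\Id .
\]
Then for $2<p<\infty$,
\[
\frac1M\,\E\Tr\Big|\sum_jd_j\Big|^p\le(Cp\beta)^p .
\]
\end{theoremb}

The operator norm of a matrix martingale is a submartingale. So Doob's inequality
gives the following.

\begin{coro}\label{bmo}
Under the assumptions of Theorem B, let $L\ge\max(3,\log M)$. Then, with
probability at least $9/10$,
\[
\max_i\Big\|\sum_{j\le i}d_j\Big\|\le CL\beta .
\]
\end{coro}

\section{Proof of Theorem \ref{t1}}

Set $L:=\log N$. It suffices to prove the theorem under the assumption
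\begin{equation}\label{N}
N\ge C_0ML^3,\qquad N\ge C_0,
\end{equation}
where $C_0$ is a large absolute constant.

\subsection{Reduction to an orbit}
Let $f_1,\dots,f_M$ be an orthonormal basis of $W$ in $L^2(\mu)$, and let
$\OO\subset\R^M$ be the image of $X$ under the map $(f_1,\dots,f_M)$. The group
acts on $\R^M$ by orthogonal matrices, and $\OO$ is an orbit. These matrices form
a compact Lie group. Since $\OO$ is connected, the identity component $G$ of this
group is transitive on $\OO$. With respect to the invariant probability measure
on $\OO$,
\[
\int y=0,\qquad\int yy^T=\Id .
\]
If a matrix $Q$ commutes with $G$, then $\langle Qy,y\rangle$ is constant on
$\OO$. Hence
\begin{equation}\label{trace}
\langle Qy,y\rangle=\Tr Q,\qquad y\in\OO .
\end{equation}
In particular $|y|^2=M$ on $\OO$. If $w$ is fixed by $G$, then
$\langle w,y\rangle$ is constant with mean zero, so $w=0$.

We have to find distinct points $x_k\in\OO$ with $\sum x_k=0$ and
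$\frac N2\Id\le\sum x_kx_k^T\le2N\,\Id$.

\subsection{The heat flow}
Let $(Y_a)$ be a basis of the Lie algebra of $G$, orthonormal for the
Hilbert--Schmidt product. The matrix $\Delta:=-\sum Y_a^2$ commutes with $G$. It
is positive definite, because $G$ has no nonzero fixed vector. Consider the
Brownian motion on $G$,
\[
dg_s=-\Delta g_s\,ds+\sqrt2\sum_aY_ag_s\,dw_a(s),\qquad g_0=\Id,
\]
where the $w_a$ are independent standard Brownian motions. The laws of $g_s$ form
a convolution semigroup, are invariant under conjugation, and tend to the Haar
measure as $s\to\infty$. Also $\E g_s=e^{-s\Delta}$.

On symmetric matrices put $\PP_sA:=\E\,g_sAg_s^T$. Then $\PP_s=e^{-s\Omega}$,
where the operator $\Omega$ is nonnegative for the Hilbert--Schmidt product. The
map $\PP_s$ preserves order, fixes $\Id$, commutes with conjugation by $G$, and
does not increase the operator norm.

For $x\in\OO$ let $\nu_{s,x}$ be the law of $g_sx$. Its barycenter is
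$e^{-s\Delta}x$. Define
\[
\Gamma_s:=\Id-e^{-2s\Delta},\qquad|z|_s:=|\Gamma_s^{-1/2}z| .
\]
Note that $\Gamma_s\le\Gamma_{as}\le a\Gamma_s$ for $a\ge1$.

\begin{claim}\label{heat}
{\rm(a)} If $\alpha\,\Id\le\sum x_kx_k^T\le\alpha'\,\Id$, then
$\alpha\Gamma_s\le\sum\Cov(\nu_{s,x_k})\le\alpha'\Gamma_s$.

{\rm(b)} For $x\in\OO$ and $p\ge2$,
\[
\Big(\int|z-e^{-s\Delta}x|_s^p\,d\nu_{s,x}(z)\Big)^{1/p}\le\sqrt{pM}.
\]
\end{claim}

\begin{proof}
(a) Put $H=\sum x_kx_k^T$. The sum of the covariances equals
$\E(g_s-e^{-s\Delta})H(g_s-e^{-s\Delta})^T$. This expression is monotone in $H$,
and it equals $\Gamma_s$ when $H=\Id$.

(b) The process $Z_u=\Gamma_s^{-1/2}(e^{-(s-u)\Delta}g_ux-e^{-s\Delta}x)$,
$0\le u\le s$, is a martingale starting at $0$. Functions of $\Delta$ commute
with the $Y_a$. So by \eqref{trace} the quadratic variation of $Z$ has the
deterministic derivative
\[
\theta(u)=2\sum_a\big|\Gamma_s^{-1/2}e^{-(s-u)\Delta}Y_ag_ux\big|^2
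=\Tr\big(2\Delta e^{-2(s-u)\Delta}\Gamma_s^{-1}\big),
\]
and $\int_0^s\theta=M$. The formula of It\^o and H\"older's inequality give
\[
\frac d{du}\E|Z_u|^p\le\frac{p(p-1)}2\,\theta(u)\,(\E|Z_u|^p)^{1-2/p}.
\]
Hence $(\E|Z_s|^p)^{2/p}\le(p-1)M$.
\end{proof}

\subsection{Passing to the next scale}
Split $\{1,\dots,N\}$, once and for all, into two \emph{groups} of size at least
$N/3$.

A \emph{state of scale $s$} consists of \emph{centers} $x_k\in\OO$ and probability
measures $\mu_k$ on $\OO$ of the following form. In one group,
$\mu_k=\nu_{s,x_k}$. In the other, $\mu_k=(1+h_k)\nu_{3s,x_k}$ with
$|h_k|\le1/2$. The \emph{error} of the state is the vector
$e:=\sum_k\int y\,d\mu_k$. The state is \emph{good} if $|e|_s\le N^{-19}$ and,
for both groups $\GG$,
\begin{equation}\label{good}
\Big\|\sum_{k\in\GG}x_kx_k^T-|\GG|\,\Id\Big\|\le\frac{|\GG|}3 .
\end{equation}
In a good state we have
\begin{equation}\label{upper}
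\sum_{k\in\GG}\int yy^Td\mu_k\le2|\GG|\,\Id .
\end{equation}

Take a good state of scale $2t$. We define a random \emph{step}, which produces a
state of scale $t$. Let $k$ run over the group with
$\mu_k=(1+h_k)\nu_{6t,x_k}$, which will be \emph{sampled}. Let $l$ run over the
group with $\mu_l=\nu_{2t,x_l}$, which will be \emph{reweighted}.

Choose independent points $y_k$ with laws $\mu_k$. These are the new centers of
the sampled group, and its new measures are $\nu_{t,y_k}$. Set
\[
r_k:=e^{-t\Delta}(y_k-\E y_k),\qquad r:=\sum_kr_k .
\]
The centers of the other group do not change. Write
\[
\nu_l:=\nu_{3t,x_l},\qquad\delta_l(z):=z-e^{-3t\Delta}x_l,\qquad
K:=\sum_l\int\delta_l\delta_l^T\,d\nu_l .
\]
By Claim \ref{heat}, \eqref{good} and \eqref{varcomp},
\begin{equation}\label{basic}
cN\Gamma_t\le K\le CN\Gamma_t,\qquad\E\,rr^T\le CK,
\end{equation}
and for $p=L$,
\begin{equation}\label{moments}
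(\E|r_k|_t^p)^{1/p}\le C\sqrt{LM},\qquad
\Big(\int|\delta_l|_t^p\,d\nu_l\Big)^{1/p}\le C\sqrt{LM}.
\end{equation}
Define the functions
\[
h_l^0:=-\langle K^{-1}r,\delta_l\rangle,\qquad
\hat h_l:=h_l^0-\langle K^{-1}e^{-t\Delta}e,\delta_l\rangle .
\]
Truncate $\hat h_l$ to the interval $[-1/4,1/4]$, subtract the mean with respect
to $\nu_l$, and call the result $h_l$. Then $|h_l|\le1/2$. The new measures of
the reweighted group are $(1+h_l)\nu_l$.

We have $\sum_l\int\hat h_l\delta_l\,d\nu_l=-r-e^{-t\Delta}e$. Therefore the new
error is
\begin{equation}\label{newerr}
e'=e^{-t\Delta}e+r+\sum_l\int h_l\delta_l\,d\nu_l
=\sum_l\int(h_l-\hat h_l)\delta_l\,d\nu_l .
\end{equation}

Let $b:=C_1\sqrt{MNL}$. Here $C_1$ is a large absolute constant, chosen before
$C_0$. We call the step \emph{successful} if $|e'|_t\le N^{-19}$ and
\begin{equation}\label{succ}
\Big\|\sum_k(y_ky_k^T-\E\,y_ky_k^T)\Big\|\le b,\qquad
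\Big\|\sum_l\int h_l(z)\,zz^Td\nu_l(z)\Big\|\le b .
\end{equation}

\begin{claim}\label{step}
The step is successful with probability at least $1-N^{-5}$. Moreover, let $B$ be
a fixed matrix function on $\OO$ with $0\le B\le M\,\Id$, and put
$\Xi_l:=\int h_lB\,d\nu_l$. Then
\begin{equation}\label{xi}
\|\E\,\Xi_l\|\le N^{-18},\qquad
\E\Big(\sum_l\Xi_l\Big)^2\le C\sum_l\Var_{\nu_l}B+N^{-30}\Id .
\end{equation}
\end{claim}

\begin{proof}
The $M$ coordinates of $(K^{-1/2}\delta_l)_l$ form an orthonormal system in
$\bigoplus_lL^2(\nu_l)$, and each $\delta_l$ has mean zero. By Bessel's
inequality, for any scalar functions $\varphi_l$,
\begin{equation}\label{bessel}
\Big|K^{-1/2}\sum_l\int\varphi_l\delta_l\,d\nu_l\Big|^2
\le\sum_l\Var_{\nu_l}\varphi_l .
\end{equation}

We first show that the truncation is negligible. Fix $l$ and $z$. The number
$h_l^0(z)$ is a sum of independent centered terms. By \eqref{basic}, their total
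variance is at most $C|\delta_l(z)|_t^2/N$, and the $k$-th term is at most
$C|r_k|_t|\delta_l(z)|_t/N$ in modulus. Theorem A with $p=L$, together with
\eqref{moments} and \eqref{N}, gives
\[
(\E|h_l^0(z)|^p)^{1/p}\le C|\delta_l(z)|_t
\Big(\sqrt{\frac LN}+\frac{L\sqrt{LM}}N\Big)
\le C|\delta_l(z)|_t\sqrt{\frac LN}.
\]
Since $|e|_t\le\sqrt2\,|e|_{2t}\le1$, we also have
$|\hat h_l-h_l^0|\le C|\delta_l|_t/N$. Integrating in $z$, we find
\[
\Big(\E\int|4\hat h_l|^p\,d\nu_l\Big)^{1/p}\le CL\sqrt{M/N}\le\exp(-100).
\]
The square of the part removed by the truncation is at most $|4\hat h_l|^p$, and
$\hat h_l$ has mean zero. Hence
\begin{equation}\label{clip}
\E\|h_l-\hat h_l\|_{L^2(\nu_l)}^2\le N^{-100}.
\end{equation}
From \eqref{basic}, \eqref{newerr}, \eqref{bessel} and \eqref{clip} we get
$\E|e'|_t^2\le CN^{-98}$. So $|e'|_t\le N^{-19}$ outside an event of probability
at most $N^{-50}$. Further,
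\[
\sum_l\|\hat h_l-h_l^0\|_{L^2(\nu_l)}^2=|K^{-1/2}e^{-t\Delta}e|^2\le CN^{-39},
\]
so that
\begin{equation}\label{close}
\sum_l\E\|h_l-h_l^0\|_{L^2(\nu_l)}^2\le N^{-38}.
\end{equation}

Next put $\Xi_l^0:=\int h_l^0B\,d\nu_l$. These matrices have mean zero. By
\eqref{close},
\begin{equation}\label{diff}
\|\E\,\Xi_l\|\le MN^{-19},\qquad
\E\Big\|\sum_l(\Xi_l-\Xi_l^0)\Big\|^2\le M^2N^{-37}.
\end{equation}
Take vectors $w,w'$ and set $\varphi=\langle Bw,w'\rangle$ and
$v=\sum_l\int\varphi\delta_l\,d\nu_l$. By \eqref{basic} and \eqref{bessel},
\[
\E\Big\langle\sum_l\Xi_l^0w,w'\Big\rangle^2=\E\langle K^{-1}r,v\rangle^2
\le C|K^{-1/2}v|^2\le C\sum_l\Var_{\nu_l}\varphi .
\]
Summing over $w'$ in an orthonormal basis, we obtain
\begin{equation}\label{ideal}
\E\Big(\sum_l\Xi_l^0\Big)^2\le C\sum_l\Var_{\nu_l}B .
\end{equation}
Together with \eqref{diff}, this proves \eqref{xi}.

It remains to check \eqref{succ}. In the first sum the terms have norm at most
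$M$. Since $(yy^T)^2=Myy^T$ on $\OO$, their total variance is at most
$2MN\,\Id$, by \eqref{upper}.

For the second sum take $B(z)=zz^T$. Then $\sum_l\Xi_l^0=\sum_k\Theta_k$, where
the matrices
\[
\Theta_k:=-\sum_l\int\langle K^{-1}r_k,\delta_l(z)\rangle\,zz^Td\nu_l(z)
\]
are independent and centered. By \eqref{ideal} and \eqref{good},
$\sum\E\Theta_k^2\le CMN\,\Id$. The Cauchy--Schwarz inequality gives
\[
\|\Theta_k\|\le|K^{-1/2}r_k|\,\sup_{|w|=1}
\Big(\sum_l\int\langle z,w\rangle^4d\nu_l\Big)^{1/2}\le C\sqrt M\,|r_k|_t .
\]
By Theorem A with $p=L$, the first sum in \eqref{succ} and the sum
$\sum\Theta_k$ both have $L^p$-norm at most
\[
C\sqrt{MNL}+CML^{3/2}\le C\sqrt{MNL}.
\]
If $C_1$ is large, Markov's inequality and \eqref{diff} show that \eqref{succ}
fails with probability at most $N^{-6}$.
\end{proof}

\subsection{Quiet scales}
We construct the initial state as follows. Apply Theorem A to independent
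uniformly distributed points of $\OO$. This gives centers satisfying
\eqref{good}. Put $h_k=0$. Choose the scale $t_0$ so large that the state is good
and, for both groups,
\begin{equation}\label{start}
\Big\|\sum_{k\in\GG}\int yy^Td\mu_k-|\GG|\,\Id\Big\|\le1 .
\end{equation}
Let $t_j:=2^{-j}t_0$. Step number $j$ leads from scale $t_{j-1}$ to scale $t_j$.
The two groups exchange roles at every step. Denote the measures after step $j$
by $\mu_{k,j}$, and set
\[
B_s(y):=\PP_s(yy^T),\qquad A_{k,j}:=\int B_{t_j}\,d\mu_{k,j},\qquad
U_j(x):=\Var_{\nu_{3t_j,x}}B_{t_j}.
\]
We have $0\le B_s\le M\,\Id$ and $\int B_s\,d\nu_{s',x}=B_{s+s'}(x)$. Hence, in
step $j$,
\begin{align}
A_{k,j}-A_{k,j-1}&=B_{t_{j-1}}(y_k)-\int B_{t_{j-1}}\,d\mu_{k,j-1}
&&\text{if $k$ is sampled},\label{inc1}\\
A_{l,j}-A_{l,j-1}&=\int h_lB_{t_j}\,d\nu_{3t_j,x_l}
&&\text{if $l$ is reweighted}.\label{inc2}
\end{align}
By \eqref{varcomp}, the variance of \eqref{inc1} lies between
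$\frac12U_{j-1}(x_k)$ and $\frac32U_{j-1}(x_k)$, where $x_k$ is the old center.

The number of steps cannot be bounded in terms of $N$. However, most steps hardly
change the matrices $A_{k,j}$. Let $\omega$ run over the distinct positive
eigenvalues of $\Omega$. There are at most $M^2$ of them. The norm
$\|B_s(y)\|_{HS}$ does not depend on $y\in\OO$, so
\[
\Tr U_j(x)=\|B_{t_j}(x)\|_{HS}^2-\|B_{4t_j}(x)\|_{HS}^2
=\sum_\omega a_\omega\big(e^{-2\omega t_j}-e^{-8\omega t_j}\big),
\]
where $a_\omega\ge0$ and $\sum a_\omega\le\|xx^T\|_{HS}^2=M^2$. It follows that
\begin{equation}\label{q}
\Tr U_j(x)+\Tr U_{j-1}(x)\le CM^2q_j^2,\qquad
q_j:=\sum_\omega\min\Big(\omega t_j,\frac1{\omega t_j}\Big)^{1/2}.
\end{equation}
Call $j$ \emph{quiet} if no product $\omega t_j$ lies in $[N^{-20},N^{20}]$, and
\emph{ordinary} otherwise. Then
\begin{equation}\label{count}
\#\{j\text{ ordinary}\}\le CM^2L\le N^2,\qquad
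\sum_{j\text{ quiet}}q_j\le CM^2N^{-10}\le N^{-8}.
\end{equation}
Consider the condition
\begin{equation}\label{quiet}
\|A_{k,j}-A_{k,j-1}\|\le N^2q_j,\qquad k=1,\dots,N .
\end{equation}
By \eqref{q}, it always holds for the reweighted indices. By Chebyshev's
inequality, it holds for all the sampled indices with probability at least
$1-C/N$.

Now fix an arbitrary $T$ and perform the steps $j=1,\dots,T$ by the following
rules.
\begin{itemize}
\item An ordinary step is performed as in Section 3.3.
\item A quiet step is performed conditionally on the event that it is successful
and satisfies \eqref{quiet}. This event has positive probability.
\item The process stops after the first step which is unsuccessful or produces a
state that is not good. From then on the $A_{k,j}$ are kept constant.
\end{itemize}
By Claim \ref{step} and \eqref{count}, all the steps that are performed are
successful with probability at least $1-N^{-3}$.

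\subsection{The sampling operator}
Fix a group $\GG$, put $n=|\GG|$, and define
\[
F_j:=\sum_{k\in\GG}\int yy^Td\mu_{k,j},\qquad
X_j:=\sum_{k\in\GG}A_{k,j}=\PP_{t_j}F_j .
\]
If step $j$ is performed, then
\begin{equation}\label{rec}
F_j=\PP_{t_j}F_{j-1}+D_j,\qquad X_j-X_{j-1}=\PP_{t_j}D_j .
\end{equation}
Here $D_j$ is the second matrix in \eqref{succ} if $\GG$ is reweighted. If $\GG$
is sampled, $D_j$ is the image of the first matrix under $\PP_{t_j}$. So
$\|D_j\|\le b$ whenever the step is successful.

\begin{claim}\label{main}
With probability at least $9/10$ the following holds. For every $j$ such that the
steps $1,\dots,j$ are performed and successful, $\|X_j-X_0\|\le CLb$.
\end{claim}

\begin{proof}
Suppose that $j$ is ordinary and step $j$ is performed. Let $\chi_j$ be the
indicator of its success, and put
\[
d_j:=\chi_j(X_j-X_{j-1})-\E_{j-1}\big[\chi_j(X_j-X_{j-1})\big].
\]
In all other cases put $d_j:=0$. These are martingale differences, and
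$\|d_j\|\le2b$. By \eqref{inc1}, \eqref{inc2} and Claim \ref{step}, the
subtracted expectation has norm at most $N^{-17}+MN^{-4}$. In view of
\eqref{count} and \eqref{quiet}, we therefore have
\[
\Big\|X_j-X_0-\sum_{i\le j}d_i\Big\|\le1
\]
as long as the steps are successful. By Corollary \ref{bmo}, it is enough to
prove that
\begin{equation}\label{goal}
\E_i\sum_{j>i}d_j^2\le CMN\,\Id\qquad\text{for all }i .
\end{equation}
We may assume that the process has not stopped by time $i$. Then
$X_i\le2N\,\Id$ by \eqref{upper}.

If $j$ is ordinary, step $j$ is performed, and $\GG$ is sampled in it, put
\[
V_j:=\sum_{k\in\GG}\E_{j-1}(A_{k,j}-A_{k,j-1})^2 .
\]
Otherwise put $V_j:=0$. In the first case $\E_{j-1}d_j^2\le V_j$, by
independence.

To estimate $\sum V_j$, write $A_{k,j}=\tilde A_{k,j}+R_{k,j}$. The term
$R_{k,j}$ is the sum, up to time $j$, of the increments of $A_{k,\cdot}$ in the
quiet steps and of their conditional means in the ordinary steps. Then
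$\tilde A_{k,j}$ is a martingale, and $\|R_{k,j}\|\le N^{-5}$ by \eqref{xi},
\eqref{count} and \eqref{quiet}. In an ordinary step in which $k$ is sampled,
$\tilde A_{k,j}$ and $A_{k,j}$ have the same increment. Using the orthogonality
of martingale increments and the inequality $A_{k,T}^2\le MA_{k,T}$, we get
\begin{equation}\label{V}
\begin{split}
\E_i\sum_{j>i}V_j&\le\sum_{k\in\GG}\E_i\tilde A_{k,T}^2
\le\sum_{k\in\GG}\big(2M\,\E_iA_{k,T}+2N^{-10}\Id\big)\\
&\le2MX_i+\Id\le CMN\,\Id .
\end{split}
\end{equation}

Now consider an ordinary step $j$ in which $\GG$ is reweighted. By \eqref{inc2}
and \eqref{xi},
\[
\E_{j-1}d_j^2\le C\Sigma_j+N^{-30}\Id,\qquad
\Sigma_j:=\sum_{l\in\GG}U_j(x_l).
\]
There are three possibilities.
\begin{itemize}
\item Step $j+1$ is performed and is ordinary. Then $\GG$ is sampled in it, and
$\Sigma_j\le2V_{j+1}$.
\item Step $j+1$ is performed and is quiet. Then
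$\|\Sigma_j\|\le CNM^2q_{j+1}^2$ by \eqref{q}. By \eqref{count}, the sum of these
bounds is at most $1$.
\item Step $j$ is the last one performed, which happens at most once. Since
$U_j(x_l)\le MA_{l,j-1}$, we have $\Sigma_j\le MX_{j-1}\le2MN\,\Id$.
\end{itemize}
Thus, along every trajectory,
\[
\sum_{j>i}\E_{j-1}d_j^2\le C\sum_{j>i}V_j+CMN\,\Id .
\]
Together with \eqref{V}, this gives \eqref{goal}.
\end{proof}

\subsection{End of the proof}
With positive probability, all the performed steps are successful and the
conclusion of Claim \ref{main} holds for both groups. Fix such a trajectory. We
show that all its states are good.

Suppose that step $j$ is performed. By \eqref{rec},
\[
F_j=\PP_{t_0-t_j}F_0+\sum_{i\le j}\PP_{t_i-t_j}D_i .
\]
Let $\ell:=\lceil\log_2N\rceil$ and $j':=\max(j-\ell,0)$. The terms with $i>j'$
contribute at most $\ell b$ to the norm. For $i\le j'$, the spectral theorem for
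$\Omega$ gives
\[
\|(\PP_{t_i-t_j}-\PP_{t_i})D_i\|\le\frac{t_j}{t_i-t_j}\|D_i\|_{HS}
\le2^{i-j+1}\sqrt M\,b .
\]
The sum of these bounds is at most $4b$. Since
$\sum_{i\le j'}\PP_{t_i}D_i=X_{j'}-X_0$, we conclude from \eqref{start} and
Claim \ref{main} that
\[
\|F_j-n\,\Id\|\le CLb .
\]
The same estimate holds for $F_{j-1}$. If $\GG$ is the group sampled in step $j$,
then by \eqref{succ} its new centers satisfy
\[
\Big\|\sum_{k\in\GG}y_ky_k^T-n\,\Id\Big\|\le\|F_{j-1}-n\,\Id\|+b
\le CC_1\sqrt{MNL^3}\le\frac n3,
\]
provided that $C_0$ is large. So the new state is good, and the process
continues.

We have shown that there are good states of arbitrarily small scale $s$. As
$s\to0$, their errors tend to zero, because $|e|\le\|\Gamma_s\|^{1/2}|e|_s$. The
distance between $x_k$ and the barycenter of $\mu_k$ also tends to zero. By
compactness, there are points $x_k\in\OO$ with
\[
\sum x_k=0,\qquad\frac{2N}3\Id\le\sum x_kx_k^T\le\frac{4N}3\Id .
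\]

Finally, suppose that $x_k=x_l$ for some $k\ne l$. The other points still span
$\R^M$, since $2M<N/2$. If a vector $w$ is orthogonal to all the $Y_ax_i$ with
$i\ne k,l$, then $Y_aw=0$ for every $a$, and so $w=0$. Hence the map
$(g_i)\mapsto\sum_{i\ne k,l}g_ix_i$ from $G^{N-2}$ to $\R^M$ is a submersion at
the identity. We can therefore move $x_k$ slightly along $\OO$, keep $x_l$ fixed,
and restore the equation $\sum x_i=0$ by a small motion of the other points.
After finitely many sufficiently small changes the points are distinct, and
$\frac N2\Id\le\sum x_kx_k^T\le2N\,\Id$. Theorem \ref{t1} is proved.

\section{Proof of Theorem \ref{t2}}

We use the decomposition from \cite{NOU1}. The functions $f\in PW_S$ are exactly
the sums
\[
f(x)=\sum_{r\in I}e^{2\pi irx/m}f_r(x),\qquad f_r\in PW_{[0,2\pi/m]},
\]
and $\|f\|^2=\sum\|f_r\|^2$. Let $J\subset[0,m)$ be finite and $\Lambda=J+m\Z$.
For each $y\in J$, apply \eqref{model} to the function $\sum_re^{2\pi iry/m}f_r$.
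This gives
\[
\sum_{\lambda\in\Lambda}|f(\lambda)|^2
=\frac1m\sum_{r,r'\in I}\langle f_r,f_{r'}\rangle
\sum_{y\in J}e^{2\pi i(r-r')y/m}.
\]
The right-hand side equals $(|J|/m)\|f\|^2$ for all $f$ if and only if
\eqref{sums} holds.

If $|I|=1$, a single node suffices. Otherwise take $X=\R/m\Z$, and let $W$ be
spanned by the functions $\cos(2\pi uy/m)$ and $\sin(2\pi uy/m)$, where $u\in I-I$
and $u>0$. Then $M=|I-I|-1<|I|^2$. Theorem \ref{t1} gives a solution of
\eqref{sums} with $|J|\le C|I-I|\log^3(2|I|)$. Since $|I-I|/m\le|S-S|$, the
theorem follows.

\medskip
To see that $|S-S|$ is the right quantity in general, take $q\ge2$, $m\ge q^2$
and
\[
I=\{0,1,\dots,q-1\}\cup\{0,q,\dots,(q-1)q\}.
\]
Then $I-I$ consists of all the integers $u$ with $|u|\le q(q-1)$. If \eqref{sums}
holds, Newton's identities force $|J|>q(q-1)$. So $D(\Lambda)\ge c|S-S|$,
although $|S|<2q/m$.

\medskip\noindent\textbf{Remark 1.}
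The content of Theorem \ref{t2} lies in the prescribed period $m$. If the period
is free, an elementary averaging over dilations gives a single progression of
density at most $C|S-S|$ on which the sampling is exact. No such dilations are
available on a compact group.

\section{Additional remarks and open problems}

\subsection{Exact discretization of the norm}
Let $V$ be an invariant space of continuous complex functions on $X$, of
dimension $n$. The functions $|f|^2$, $f\in V$, span a real invariant space of
dimension at most $n^2$. Apply Theorem \ref{t1} to the functions of mean zero in
this space.

\begin{coro}
There are $N\le Cn^2\log^3(2n)$ points of $X$ such that
\[
\frac1N\sum_{k=1}^N|f(x_k)|^2=\int_X|f|^2d\mu,\qquad f\in V .
\]
\end{coro}

Kane's theorem gives the order $n^4$. The example in Section 4 shows that the
exponent $2$ is sharp.

\subsection{Spherical and unitary designs}
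The polynomials of degree at most $t$ on the sphere $S^d$ form a space of
dimension
\[
D=\binom{d+t}d+\binom{d+t-1}d .
\]

\begin{coro}
For all $d,t\ge1$ and every $N\ge CD\log^3(2D)$, there is a spherical $t$-design
on $S^d$ with $N$ points.
\end{coro}

Every such design has at least $\binom{d+\lfloor t/2\rfloor}d$ points \cite{DGS}.
So the corollary determines the minimal size up to a factor $C2^d\log^3(2D)$, for
all $d$ and $t$. When $d$ is fixed and $t\to\infty$, the bound of \cite{BRV} is
better by the logarithmic factor. When $t$ is fixed and $d\to\infty$, see
\cite{D}. The point here is the uniformity in both parameters.

In the same way, take $X=U(d)$ and the polynomials which are homogeneous of
degree $t$ in the matrix entries and of degree $t$ in their conjugates.
Theorem \ref{t1} gives exact unweighted unitary $t$-designs with at most
$CD\log^3(2D)$ elements, where now $D=\binom{d^2+t-1}t^2$.

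\subsection{Open problems}
\begin{itemize}
\item[1.] Can the factor $\log^3(2M)$ be removed from Theorem \ref{t1}, at least
on the circle? The logarithms come from the random choice of the points. For
sampling inequalities, the corresponding loss was eliminated in \cite{NOU1,NOU2}
by the deterministic results of \cite{BSS,MSS}. We do not know how to combine
those results with exact corrections at all scales.

\item[2.] Does Theorem \ref{t1} hold when $\mu$ is replaced by a measure whose
density lies between two positive constants? Our proof uses the invariance of
$\mu$ at every step, since smoothing by the heat flow must preserve the
equations.
\end{itemize}

\end{document}
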